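\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newenvironment{proof}{\medskip\noindent{\em Proof.} }{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbf R}
\newcommand{\dv}{\operatorname{div}}
\title{Nonuniqueness in the Lorentzian Calder\'on problem\\ with full and partial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that in every space dimension $n\ge2$ the Dirichlet-to-Neumann map of the wave equation does not determine a smooth Lorentzian metric up to isometry, even when the metric is uniformly close to the Minkowski metric and its light rays are almost straight and have no conjugate points. If an arbitrarily small part of the boundary is inaccessible, uniqueness can fail for perturbations that are small with any number of derivatives. The proof produces a wave which stays in a compact set for all time although no ray is trapped. Thus the geometric control condition does not imply observability for smooth time dependent coefficients.
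\end{abstract}

\noindent{\bf Keywords and Phrases:} Dirichlet-to-Neumann map, Lorentzian metric, unique continuation, geometrical optics.

\noindent{\bf Mathematics Subject Classification:} 35R30, 35L05, 35A02

\section{Introduction}

Calder\'on's problem is to recover the coefficients of a second order equation from the Cauchy data of its solutions. Kenig, Sj\"ostrand and Uhlmann \cite{KSU} proved, in dimension at least three, that a bounded potential is determined by measurements on neighborhoods of the front and back faces of the boundary, as seen from a point outside the convex hull. Their method rests on Carleman estimates, hence on the sign of a Poisson bracket. For elliptic equations the geometric restrictions have since been removed. According to the recent preprint \cite{O}, a smooth Riemannian metric in dimension at least three is determined, up to isometry, by the Dirichlet-to-Neumann (DN) map on any open part of the boundary.

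The same question for a Lorentzian metric is known as the Lorentzian Calder\'on problem. For time independent metrics it has a positive answer, by the boundary control method \cite{BK} and Tataru's unique continuation theorem \cite{T}. Eskin \cite{E} extended this to coefficients that are analytic in time. For smooth metrics the DN map determines the lens relation \cite{SY}. It determines the conformal factor under curvature bounds and near the Minkowski metric \cite{AFO1,AFO2}, and the Minkowski metric itself is rigid \cite{ORS}. Counterexamples for certain restrictions of the DN map were given in \cite{LO}. Of course nothing can be recovered in a region that cannot exchange signals with the boundary. This leaves the question whether the full DN map determines a smooth metric whose light rays all cross the domain without focusing. We show that it does not.

Let $n\ge2$, and let $\Omega\subset\R^n$ be a bounded connected open set with smooth boundary. Put $g_0=-dt^2+dx^2$. All our metrics $g$ are smooth and uniformly close to $g_0$. For $f\in C_0^\infty(\R\times\partial\Omega)$ we can therefore solve
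\begin{equation}\label{ibvp}
\Box_gv=0\ \hbox{ in }\R\times\Omega,\qquad v|_{\R\times\partial\Omega}=f,\qquad v=0\ \hbox{ for }t\ll0 .
\end{equation}
The DN map is $\Lambda_gf=\partial_\nu v|_{\R\times\partial\Omega}$. For an open set $\Gamma\subset\partial\Omega$, we call $g_1,g_2$ {\em $\Gamma$-isometric} if $\Psi^*g_2=g_1$ for some diffeomorphism $\Psi$ of $\R\times\overline\Omega$ fixing $\R\times\Gamma$ pointwise. Our main result is the following.

\begin{theo}\label{T1}
For every $\epsilon>0$ there are smooth Lorentzian metrics $g_1,g_2$ on $\R^{1+n}$, periodic in $t$, and a compact set $K\subset\Omega$ with these properties.
\begin{itemize}
\item[(i)] $g_j=g_0$ outside $\R\times K$, and $\sup|g_j-g_0|<\epsilon$.
\item[(ii)] Along every null geodesic of $g_j$, the velocity $dx/dt$ stays within $\epsilon$ of a fixed unit vector. No two points of $\R\times\overline\Omega$ are conjugate along a null geodesic.
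\item[(iii)] $\Lambda_{g_1}=\Lambda_{g_2}$, but $g_1$ and $g_2$ are not $\partial\Omega$-isometric.
\end{itemize}
\end{theo}

By (ii), every null geodesic through a point of the cylinder comes from the boundary and returns to it within a bounded time. For partial data the metrics can be taken much closer to $g_0$.

\begin{theo}\label{T2}
Let $x_0\notin\overline\Omega$, and let $R$ be smaller than, and sufficiently close to, $\max_{\overline\Omega}|x-x_0|$. Put $\Gamma=\{x\in\partial\Omega;\ |x-x_0|<R\}$. For every $k$ and $\epsilon>0$ there are smooth metrics $g_1,g_2$ on $\R\times\overline\Omega$, with $\|g_j-g_0\|_{C^k}<\epsilon$ and $g_j=g_0$ for $|x-x_0|\le R$, which are not $\Gamma$-isometric and satisfy
$$\Lambda_{g_1}f=\Lambda_{g_2}f\ \hbox{ on }\R\times\Gamma,\quad\hbox{for all }f\in C_0^\infty(\R\times\Gamma).$$
\end{theo}

When $\Omega$ is a ball, the omitted set $\partial\Omega\setminus\Gamma$ can be an arbitrarily small cap around any point. Thus the partial data theorems of \cite{KSU,O} have no analogue for smooth time dependent metrics.

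Theorem \ref{T1} is deduced from a failure of unique continuation.

\begin{theo}\label{T3}
For every $\epsilon>0$ there is a smooth time periodic metric $g$ satisfying (i) and (ii) above, and a smooth, real, time periodic function $u\not\equiv0$, such that
$$\Box_gu=0\ \hbox{ in }\R^{1+n},\qquad\operatorname{supp}u\subset\R\times K .$$
\end{theo}

Here the uniform norm in (i) cannot be replaced by the $C^1$ norm. For $C^1$-small perturbations of $g_0$ the cylinders $|x|=r$ are strongly pseudoconvex, and H\"ormander's uniqueness theorem \cite[Ch.~28]{H1} excludes such a $u$.

For time independent coefficients, observability holds when every ray meets the observed region within a fixed time \cite{BLR}. In Theorem \ref{T3} this geometric control condition holds for $\Omega\setminus K$, and yet we have:

\begin{coro}
For the metric of Theorem \ref{T3}, observation on $\R\times(\Omega\setminus K)$ does not determine solutions of the homogeneous Dirichlet problem. The Cauchy data at any fixed time of the solutions of (\ref{ibvp}) are not dense in $L^2(\Omega)\times H^{-1}(\Omega)$.
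\end{coro}

The first assertion is immediate. For the second, Green's formula shows that every solution of (\ref{ibvp}) has zero symplectic product with $u$ on every time slice.

The two metrics in each theorem are conformal. We make no claim about the recovery of the conformal class, or of a potential when the metric is known.

Several ideas are borrowed. Daud\'e, Kamran and Nicoleau \cite{DKN} turned a failure of unique continuation into a conformal counterexample, for elliptic equations with H\"older coefficients and partial data. Superposing waves of increasing frequency, each cut off where others dominate, is the classical way to violate unique continuation; see \cite{Ku,H2,A,AB}. Section \ref{S4} uses a quantitative form of Sard's argument, as in \cite{Y}, and Section \ref{S7} uses a resonance of Wigner--von Neumann type. What is added here is a closed cylinder which traps no ray but violates pseudoconvexity at every point, and a construction, global along this cylinder, which changes only the real principal coefficients.

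The paper is organized as follows. Section \ref{S2} contains the conformal reduction and the construction of the cylinder. In Section \ref{S3} we build geometrical optics solutions along rays that graze it. In Section \ref{S4} we add them so that the sum has only nondegenerate critical points, and in Section \ref{S5} we absorb the error into the metric. The simpler Theorem \ref{T2} is proved in Section \ref{S6}, and Theorems \ref{T1} and \ref{T3} in Section \ref{S7}.

\section{Remarks about conformal factors and concave cylinders}\label{S2}

We write $z=(t,x)$. The symbols $\nabla$ and $\dv$ refer to all $n+1$ variables, with the Euclidean structure, and $G_0=\operatorname{diag}(-1,1,\dots,1)$. A symmetric matrix field $\mathcal A$ close to $G_0$ defines the metric
\begin{equation}\label{metric}
g=|\det\mathcal A|^{1/(n-1)}\mathcal A^{-1}.
\end{equation}
Then $|\det g|^{1/2}g^{-1}=\mathcal A$, so $\Box_gv=0$ means $\dv(\mathcal A\nabla v)=0$. Multiplying $\mathcal A$ by $w^2$ multiplies $g$ by $w^{4/(n-1)}$.

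\begin{lemma}\label{conf}
Let $\Gamma\subset\partial\Omega$ be open and nonempty. Suppose that $\Box_{g_1}w=0$ and $w>0$ in $\R\times\overline\Omega$, that $w=1$ near $\R\times\Gamma$, and that $w\not\equiv1$. Put $g_2=w^{4/(n-1)}g_1$. Then $\Lambda_{g_1}f=\Lambda_{g_2}f$ on $\R\times\Gamma$ for $f\in C_0^\infty(\R\times\Gamma)$, and $g_1,g_2$ are not $\Gamma$-isometric.
\end{lemma}

\begin{proof}
The identity
$$\dv\big(w^2\mathcal A\nabla(v/w)\big)=w\dv(\mathcal A\nabla v)-v\dv(\mathcal A\nabla w)$$
shows that if $v$ solves (\ref{ibvp}) for $g_1$, then $v/w$ solves it for $g_2$ with the same $f$. The two solutions agree near $\R\times\Gamma$, which gives the first claim.

Suppose that $\Psi^*g_2=g_1$ and that $\Psi$ fixes $\R\times\Gamma$. The metrics agree near this set and $\Psi$ preserves normal geodesics, so $\Psi$ is the identity on an open set. It is a conformal transformation of $g_1$. On a connected manifold of dimension at least three, in any signature, a conformal transformation is determined by its 2-jet at one point \cite[Ch.~I]{Ko}. Hence $\Psi$ is the identity and $w\equiv1$, a contradiction.
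\end{proof}

Let $G(t,x)$ be a smooth symmetric matrix, uniformly close to $G_0$ and $T$-periodic in $t$. By a {\em ray} we mean the projection of a null bicharacteristic of $p(z,\zeta)=\langle G\zeta,\zeta\rangle$, parametrized by $t$. Let $\rho$ be one of the two functions $\pm(1-|x|)$. We shall use the following condition.
\begin{itemize}
\item[(C)] There are $a\in(0,1/10)$ and $c>0$ such that through every point with $0\le\rho\le5a$ there is a ray with $\dot\rho=0$ and $\ddot\rho\ge c$ at that point.
\end{itemize}
This is the sign opposite to the one required for unique continuation from $\rho<0$ to $\rho>0$. It holds for $G_0$ and $\rho=|x|-1$. For $\rho=1-|x|$ it requires rays that bend inwards. We obtain this without trapping by letting the bending direction rotate rapidly.

To measure the deviation of rays, write the future directed null covectors as $(-h(t,x,\xi),\xi)$, with $h>0$. The rays are the projections of the Hamilton flow of $h$. For $G_0$ we have $h=|\xi|$, and we call the flow free.

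\begin{prop}\label{back}
Let $\epsilon,T_0>0$. There is a smooth time periodic $G$, with $G=G_0$ for $|x|\notin[\frac12,\frac32]$ and $|G-G_0|<\epsilon$, such that:
\begin{itemize}
\item[(a)] Condition (C) holds for $\rho=1-|x|$.
\item[(b)] If $u$ and $\sigma$ are functions of $(t,|x|)$, then $\dv(\sigma G\nabla u)=\dv(\sigma G_0\nabla u)$.
\item[(c)] On time intervals of length at most $T_0$, the velocity of each ray stays within $\epsilon$ of a fixed unit vector, and there are no conjugate points. This remains true after any perturbation of $G$ that is sufficiently small in $C^2$.
\end{itemize}
\end{prop}

\begin{proof}
Write $\zeta=(\xi_0,\xi)$, $L_{jk}=x_j\xi_k-x_k\xi_j$ and $|L|^2=\sum_{j<k}L_{jk}^2$. For $n\ge3$ let
$$e(s)=\sqrt{2/n}\,(\cos s,\sin s,\cos2s,\sin2s,\dots),$$
with last coordinate $n^{-1/2}$ when $n$ is odd. Then $|e|=1$ and $e\otimes e$ has mean $I/n$. Set
$$Q=\tfrac n2|Le(s)|^2-|L|^2\quad(n\ge3),\qquad
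Q=2\xi_0L_{12}\cos s-L_{12}^2\cos2s\quad(n=2).$$
In both cases $Q$ has mean zero in $s$. Moreover, for each $s$ and each unit vector $x$, there is a unit vector $\xi\perp x$ such that $Q\ge\frac12$ when $\xi_0=-1$. For $n\ge3$, choose $\xi$ with $e(s)\in\operatorname{span}(x,\xi)$, which gives $Q=\frac n2-1$. For $n=2$, one of the two choices gives $Q=1+2|\cos s|-2\cos^2s\ge1$.

Take $F\in C_0^\infty(-1,1)$ with $F(0)=0$ and $F'(0)=10$. With $r=|x|$ and small $\delta,\tau>0$, define $G$ by
$$p=-\xi_0^2+|\xi|^2+f(r)\,Q|_{s=t/\tau},\qquad f(r)=\delta F\big((r-1)/\delta\big).$$
Its period is $T=2\pi\tau$, and $G-G_0=O(\delta)$.

In polar coordinates $|\xi|^2=\xi_r^2+r^{-2}|L|^2$, and $Q$ does not depend on $r$ or $\xi_r$. Therefore
$$H_pr=2\xi_r,\qquad H_p^2r=4r^{-3}|L|^2-2f'(r)Q .$$
At $r=1$ the covectors chosen above are null, with $H_pr=0$ and $H_p^2r\le-6$. For $r$ near $1$ we keep $L$ and $\xi_r=0$, and adjust $\xi_0$ slightly to keep $p=0$. By compactness this proves (a), with $a$ depending on $\delta$ and $\tau$.

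The tensor $G-G_0$ is a sum of tensor products of $\partial_t$ and rotation fields, with coefficients depending on $(t,r)$ and with no term $\partial_t\otimes\partial_t$. These fields are divergence free, and the rotations annihilate functions of $(t,r)$. This gives (b).

For (c), solve $p=0$ for $\xi_0$ to get
$$h=|\xi|+f\,h_1(t/\tau,x,\xi)+f^2h_2(t/\tau,x,\xi,f),\qquad h_1=\frac{Q|_{\xi_0=-|\xi|}}{2|\xi|},$$
with $h_2$ smooth. Since $h_1$ has mean zero, the time average of $h$ is $\bar h=|\xi|+f^2\bar h_2$. We use the classical averaging theorem \cite{SVM}: if $X(s,y)$ is smooth and periodic in $s$, the flow of $\dot y=X(t/\tau,y)$ converges as $\tau\to0$ to the flow of the mean of $X$, uniformly on compact sets and for bounded elapsed time. Applying it also to the variational equations gives convergence in $C^1$. By homogeneity we may take $|\xi|=1$ initially.

The first derivatives of $\bar h-|\xi|$ are $O(\delta)$. The second derivatives are $O(1)$ and supported in $|r-1|\le\delta$. A trajectory of $\bar h$ is thus $O(\delta)$-close to a free one, and spends a time $O(\sqrt\delta)$ in that shell. By Gronwall's lemma the flow of $\bar h$ is $O(\sqrt\delta)$-close in $C^1$ to the free flow. Choosing first $\delta$ and then $\tau$ small, we make the flow of $h$ $\epsilon'$-close in $C^1$ to the free flow, for any given $\epsilon'>0$. We may also assume that $h_\xi$ and $h_{\xi\xi}$ are $\epsilon'$-close to their free values, while $|h_{\xi x}|\le C$ with $C$ independent of $\delta,\tau$. These bounds persist under $C^2$-small changes of $G$, and they give the assertion about velocities.

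Finally, let $(X,\Xi)$ solve the variational equations with $X(s)=0$ and $\Xi(s)=\eta$, a unit vector orthogonal to $\xi(s)$. We must show $X(t)\ne0$ for $0<|t-s|\le T_0$. From $\dot X=h_{\xi\xi}\Xi+h_{\xi x}X$ we get
$$X(t)=(t-s)\big(\eta+O(\epsilon')+O(|t-s|)\big).$$
This settles $|t-s|\le c_0$, for some $c_0>0$ independent of $\epsilon'$. For larger $|t-s|$ we use $X(t)=(t-s)\eta+O(\epsilon')$.
\end{proof}

\section{Construction of geometrical optics solutions}\label{S3}

In Sections \ref{S3}--\ref{S5} we fix $G$ and $\rho$ satisfying (C). Let $\lambda$ be a large parameter. Let $\sigma(x)$ be a smooth function, possibly depending on $\lambda$, with
\begin{equation}\label{sig}
\tfrac12\le\sigma\le2,\qquad|\partial^\alpha\sigma|\le C_\alpha\lambda^{|\alpha|}.
\end{equation}
We put
$$Pv=\dv(\sigma G\nabla v),\qquad\mu=\lambda/\rho\quad(0<\rho\le5a).$$
Note that $\mu\ge\lambda$ and $|\nabla\mu|\le\mu^2$. Hence $e^{-\mu}$ varies by a bounded factor over distances $O(\mu^{-2})$.

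For a positive weight $m$, we write $v=O^*(m)$ if for each $\alpha$ there are $C,N$ with $|\partial^\alpha v|\le C\mu^Nm$. We write $v=O^\infty(m)$ if for all $\alpha,N$ there is $C$ with $|\partial^\alpha v|\le C\mu^{-N}m$. The constants are always independent of $\lambda$. A function that is $O^*(e^{-\mu})$ or $O^\infty(1)$ extends smoothly by zero to $\rho\le0$. In the second case it also tends to zero in every $C^k$ norm as $\lambda\to\infty$. A function is called {\em antiperiodic} if $v(t+T,x)=-v(t,x)$.

\begin{prop}\label{beams}
There is $N_1\ge3$ such that the following holds for large $\lambda$. For each point $b$ with $0<\rho(b)\le4a$ there are real antiperiodic functions $v_{b,0},\dots,v_{b,n}$, supported in $\frac12\rho(b)\le\rho\le\frac54\rho(b)$, with
\begin{equation}\label{vb}
v_{b,j}=O^*(e^{-\mu}),\qquad Pv_{b,j}=O^\infty(e^{-\mu}),
\end{equation}
uniformly in $b$. On the ball $D_b$ with center $b$ and radius $\mu(b)^{-N_1}$, the matrix $M_b=(\nabla v_{b,0},\dots,\nabla v_{b,n})$ satisfies
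\begin{equation}\label{Mb}
|M_b^{-1}|\le C\mu e^{\mu}.
\end{equation}
\end{prop}

\begin{proof}
Write $b=(t_b,x_b)$, $\rho_b=\rho(b)$ and $\mu_b=\mu(b)$. Take the ray through $b$ given by (C), and let $V$ be its velocity at $b$. The velocities of the rays through $b$ form an ellipsoid, so there is a second ray whose velocity $V'$ satisfies $|V'-V|=\mu_b^{-1}$. Along both rays $|\dot\rho(t_b)|\le C\mu_b^{-1}$, and $c/2\le\ddot\rho\le C$ on a time interval of fixed length around $t_b$. Thus, at points within distance $C\mu_b^{-2}$ of either ray,
\begin{equation}\label{depth}
c'(t-t_b)^2-C'\mu_b^{-2}\le\rho-\rho_b\le C'(t-t_b)^2+C'\mu_b^{-2}.
\end{equation}

Fix one of the two rays, and let $(\xi_0,\xi)$ be its covector at $b$, with $|\xi|=1$. Solve
$$\langle G\nabla\psi,\nabla\psi\rangle=0,\qquad\psi(t_b,x)=\xi\cdot(x-x_b),\qquad\partial_t\psi(b)=\xi_0 .$$
By compactness and periodicity, the real phase $\psi$ exists in a neighborhood of $b$ of fixed size, with uniform bounds on all derivatives. Put $P_0=\dv G\nabla$ and $q=\sigma^{-1/2}P_0\sigma^{1/2}$. Then
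$$\sigma^{-1/2}P\sigma^{-1/2}=P_0-q,\qquad|\partial^\alpha q|\le C_\alpha\mu_b^{2+|\alpha|}.$$
With $\mathcal L=2G\nabla\psi\cdot\nabla+P_0\psi$, solve the transport equations
$$\mathcal LA_0=0,\qquad\mathcal LA_{l+1}=i(P_0-q)A_l .$$
At $t=t_b$ we prescribe $A_l=0$ for $l\ge1$, and
$$A_0=(x-x_b)_j\,\chi\big(\mu_b^2(x-x_b)\big).$$
Here $1\le j\le n$, and $\chi$ is a fixed cutoff equal to $1$ near $0$. All $A_l$ are supported within distance $C\mu_b^{-2}$ of the ray. By induction,
$$|\partial^\alpha A_l|\le C_{l,\alpha}\,\mu_b^{4l+2|\alpha|-2}.$$
Let $k=\mu_b^6$. Form the Borel sum $A\sim\sum k^{-l}A_l$, keeping the term of order $l\ge1$ only when $\mu_b$ exceeds a sufficiently large number depending on $l$. Then $e^{ik\psi}A=O^*(1)$ and $(P_0-q)(e^{ik\psi}A)=O^\infty(1)$, where for the moment $\mu$ is replaced by $\mu_b$.

Let $\vartheta\in C_0^\infty(-1,1)$ equal $1$ on $[-\frac12,\frac12]$. With a small fixed $c_1>0$, set
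$$v=e^{-\mu_b}\,\sigma^{-1/2}\,\vartheta\Big(\frac{t-t_b}{c_1\sqrt{\rho_b}}\Big)\operatorname{Re}\big(e^{ik\psi}A\big).$$
We choose $c_1$ so that the support lasts less than $T/2$ and, by (\ref{depth}), lies in $\frac12\rho_b\le\rho\le\frac54\rho_b$. On the support, (\ref{depth}) also gives $\mu\le\mu_b+C$, that is, $e^{-\mu_b}\le Ce^{-\mu}$. Where the time cutoff is not locally constant, (\ref{depth}) gives $\rho\ge(1+c_2)\rho_b$, and hence
$$e^{-\mu_b}\le e^{-c_3\mu_b}e^{-\mu}$$
with fixed $c_2,c_3>0$. So $v$ satisfies (\ref{vb}). The same is true of the antiperiodic function $\sum_{m\in\mathbf Z}(-1)^mv(t+mT,x)$, which we use in place of $v$.

At $b$ we have $\psi=0$ and $A=0$. The first transport equation gives, for the first ray,
$$e^{\mu_b}\sigma^{1/2}\nabla v(b)=(-V_j,e_j)+O(\mu_b^{-2}),$$
where $e_j$ is the $j$th basis vector of $\R^n$. For the second ray $V'$ replaces $V$. Let $v_{b,1},\dots,v_{b,n}$ be the functions for the first ray. Let $v_{b,0}$ be the function for the second ray and an index $j$ with $|V_j'-V_j|\ge n^{-1/2}\mu_b^{-1}$. Then (\ref{Mb}) holds at $b$. It extends to $D_b$ by (\ref{vb}) if $N_1$ is large.
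\end{proof}

\section{Superpositions with nondegenerate critical points}\label{S4}

Choose a set $\mathcal B$ of points $b$ with $0<\rho(b)\le4a$, modulo translation by $T$, such that the balls $D_b$ cover this region and
\begin{equation}\label{count}
\#\{b\in\mathcal B;\ \mu(b)\le R\}\le CR^{C}\qquad(R\ge1).
\end{equation}
A maximal separated set in each dyadic range of $\mu$ will do. For coefficients $c=(c_{b,j})$ in $[-1,1]$, put
$$U_c=\sum_{b\in\mathcal B}\sum_{j=0}^nc_{b,j}v_{b,j}.$$
Only $O(\mu^C)$ terms are nonzero near a given point. Hence, uniformly in $c$,
\begin{equation}\label{U}
U_c=O^*(e^{-\mu}),\qquad PU_c=O^\infty(e^{-\mu}).
\end{equation}

Let $s(\cdot)$ denote the least singular value of a matrix. We say that $u$ is {\em nondegenerate} on a set if, for some $N$ independent of $\lambda$,
\begin{equation}\label{nd}
|\nabla u|+s(\nabla^2u)\ge\mu^{-N}e^{-\mu}
\end{equation}
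on that set.

\begin{prop}\label{morse}
Let $\rho_1\in[a,4a]$, possibly depending on $\lambda$. Let $u_1$ be real, antiperiodic and $O^*(e^{-\mu})$ on $0<\rho<\rho_1$. For large $\lambda$ there is a choice of $c$ such that $u=u_1+U_c$ is nondegenerate on $0<\rho\le\rho_1-\lambda^{-2}$.
\end{prop}

\begin{proof}
Let the $c_{b,j}$ be independent and uniformly distributed in $[-1,1]$. Fix a ball $D_b$ which meets the stated region. It is contained in $0<\rho<\rho_1$. Condition on all coefficients except $c_b=(c_{b,j})_j\in\R^{n+1}$. On $D_b$ we can write
$$\nabla u(z)=M_b(z)\big(c_b-\beta(z)\big),$$
where $\beta$ does not depend on $c_b$. By (\ref{Mb}) and (\ref{U}), $\|\beta\|_{C^2(D_b)}\le K_b:=C\mu(b)^{N'}$, for a fixed $N'$.

Let $\eta=\mu(b)^{-N''}$, with $N''$ large. Call $c_b$ bad if some $z\in D_b$ satisfies both
$$|c_b-\beta(z)|\le\eta^2\qquad\hbox{and}\qquad s(D\beta(z))\le\eta .$$
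Cover $D_b$ by $O(\eta^{-n-1})$ cubes of side $\eta$. If a cube contains a point with $s(D\beta)\le\eta$, Taylor's formula shows that the $\eta^2$-neighborhood of its image lies in a box with $n$ sides $CK_b\eta$ and one side $CK_b\eta^2$. So $c_b$ is bad with probability at most $CK_b^{n+1}\eta$. By (\ref{count}), the sum of these probabilities over $b$ is less than $1$ if $N''$ and $\lambda$ are large. Fix $c$ such that no $c_b$ is bad.

Let $z\in D_b$. If $|c_b-\beta(z)|>\eta^2$, then $|\nabla u|\ge C^{-1}\mu^{-1}e^{-\mu}\eta^2$ by (\ref{Mb}). Otherwise $s(D\beta(z))>\eta$, and
$$\nabla^2u=-M_bD\beta+O\big(\mu^Ce^{-\mu}\eta^2\big),$$
with $C$ independent of $N''$. For large $N''$ it follows that $s(\nabla^2u)\ge C^{-1}\mu^{-1}e^{-\mu}\eta$. This proves (\ref{nd}).
\end{proof}

\section{Correction of the coefficients}\label{S5}

We now make an approximate solution exact by changing $G$. If $E$ is antiperiodic, the vector field
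\begin{equation}\label{J}
J_E=\Big(\frac12\int_t^{t+T}E(t',x)\,dt',\,0,\dots,0\Big)
\end{equation}
is $2T$-periodic and satisfies $\dv J_E=-E$. Our weights do not depend on $t$, so $J_E$ obeys the same estimates as $E$.

Where $\nabla u\ne0$, the symmetric matrix
\begin{equation}\label{S}
S(J,u)=\frac{J\otimes\nabla u+\nabla u\otimes J}{|\nabla u|^2}-\frac{(J\cdot\nabla u)\,\nabla u\otimes\nabla u}{|\nabla u|^4}
\end{equation}
satisfies $S(J,u)\nabla u=J$. The next result deals with the critical points.

\begin{prop}\label{absorb}
Let $\rho_1\in[a,4a]$, and let $u=O^*(e^{-\mu})$ be real, antiperiodic and nondegenerate on $0<\rho<\rho_1$. Let $E=O^\infty(e^{-\mu})$ be real and antiperiodic, and vanish for $\rho\ge\rho_1-\lambda^{-2}$. For large $\lambda$ there is a real symmetric $2T$-periodic matrix field $B=O^\infty(1)$, vanishing near $\rho=\rho_1$, such that
$$\dv(\sigma B\nabla u)=-E\qquad\hbox{on }0<\rho<\rho_1 .$$
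\end{prop}

\begin{proof}
We work with $t$ modulo $2T$. Let $z_i$ be the critical points of $u$ in $0<\rho\le\rho_1-\frac12\lambda^{-2}$, and put $\mu_i=\mu(z_i)$. We apply the inverse function theorem, using (\ref{nd}) and the bounds on the derivatives of $u$. It gives an exponent $N_2$ such that
$$y=e^{\mu_i}\nabla u$$
is a coordinate system on a neighborhood $W_i=\{|y|<\mu_i^{-N_2}\}$ of $z_i$. The coordinate change and its inverse have all derivatives bounded by powers of $\mu_i$. For $N_2$ large, the $W_i$ are disjoint and have diameter at most $\mu_i^{-3}$.

Let $W_i'$ be the part of $W_i$ where $|y|<\frac14\mu_i^{-N_2}$. There is $N_3$ such that
\begin{equation}\label{low}
|\nabla u|\ge\mu^{-N_3}e^{-\mu}\qquad\hbox{on }\{0<\rho\le\rho_1-\tfrac34\lambda^{-2}\}\setminus\textstyle\bigcup W_i' .
\end{equation}
Indeed, at a point with a smaller gradient, (\ref{nd}) bounds $s(\nabla^2u)$ from below. If $N_3$ is large, the inverse function theorem then produces a critical point $z_i$ so close that the given point lies in $W_i'$.

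Identify a vector field $J$ with the $n$-form $\iota_J\,dz$, so that $\dv$ corresponds to $d$. On $W_i$, let $\mathcal K_i$ be the radial homotopy operator of Poincar\'e's lemma in the coordinates $y$. For $J=J_E$ we have
$$J=d\mathcal K_iJ+\mathcal K_i\,dJ .$$
The form $dJ$ has top degree. Therefore $\mathcal K_i\,dJ$ corresponds to a smooth multiple of the Euler field $\sum y_j\partial_{y_j}$. In the original coordinates this field is $(\nabla^2u)^{-1}\nabla u$. Thus
$$J=d\mathcal K_iJ+h_i(\nabla^2u)^{-1}\nabla u\quad\hbox{on }W_i,$$
where $h_i$ and $\mathcal K_iJ$ are $O^\infty(e^{-\mu})$, uniformly in $i$.

Choose $\chi_i\in C_0^\infty(W_i)$, equal to $1$ near $\overline{W_i'}$, with $\chi_i=O^*(1)$. Put
$$B'=\sum_i\chi_ih_i(\nabla^2u)^{-1},\qquad J'=J-\sum_id(\chi_i\mathcal K_iJ)-B'\nabla u .$$
The matrix $B'$ is symmetric and $O^\infty(1)$. The field $J'$ is $O^\infty(e^{-\mu})$, and it vanishes near each $\overline{W_i'}$. It also vanishes for $\rho\ge\rho_1-\frac34\lambda^{-2}$, as does $B'$, because only those $W_i$ that meet $\operatorname{supp}J$ contribute. By (\ref{low}), $S(J',u)$ is smooth and $O^\infty(1)$. We define $\sigma B=B'+S(J',u)$. Then
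$$\sigma B\nabla u=J-\sum_id(\chi_i\mathcal K_iJ),$$
whose divergence is $\dv J=-E$.
\end{proof}

\section{End of the proof of Theorem \ref{T2}}\label{S6}

By a translation and a dilation of space-time we may assume that $x_0=0$ and $R=1$. Take
$$G=G_0,\qquad\sigma=1,\qquad\rho=|x|-1,\qquad T=1,\qquad a=1/20 .$$
Condition (C) holds. If the original $R$ is close enough to $\max_{\overline\Omega}|x-x_0|$, then $\Gamma$ is nonempty and $\overline\Omega\subset\{\rho<2a\}$.

Proposition \ref{morse}, with $u_1=0$ and $\rho_1=4a$, gives a function $u=U_c$ that is nondegenerate on $0<\rho<3a$. Let $\chi(\rho)$ equal $1$ for $\rho\le2a$ and $0$ for $\rho\ge5a/2$. Apply Proposition \ref{absorb} with $E=\chi Pu$ and $\rho_1=3a$. Extending $u$ and $B$ by zero to $\rho\le0$, we obtain
$$\dv\big((G_0+B)\nabla u\big)=0\qquad\hbox{for }\rho<2a .$$

Let $g_1$ correspond to $G_0+B$ by (\ref{metric}). For large $\lambda$ it is as close to $g_0$ in $C^k$ as we wish. By (\ref{nd}), $u$ does not vanish identically on the nonempty open set $\R\times(\Omega\cap\{\rho>0\})$. Since $u$ is periodic, $w=1+\epsilon'u$ is positive and close to $1$ in $C^k$ when $\epsilon'>0$ is small. The theorem follows from Lemma \ref{conf}. \hfill$\Box$

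\section{Solutions with compact support in space}\label{S7}

In this section we prove Theorems \ref{T3} and \ref{T1}. After a translation and a dilation, $\Omega$ contains $K=\{|x|\le2\}$. Let $G$ be given by Proposition \ref{back}, with a small tolerance and with $T_0=2\operatorname{diam}\Omega$. Let $\rho=1-|x|$, and let $T$ and $a$ be the corresponding constants.

The waves of Section \ref{S3} are available only in the thin layer $0<\rho\le5a$. We shall join them to an exact radial solution which decays outwards across this layer. The decay is produced by a small resonant conformal factor $\sigma$, which has no effect on the rays.

Fix a small $\beta\in(0,\frac12]$. Let $\omega$ be a large odd multiple of $\pi/T$, and set $\lambda=\beta a^2\omega/8$.

\begin{lemma}\label{core}
There is a radial function $\sigma$ satisfying (\ref{sig}), with $|\log\sigma|\le\beta$ and $\sigma=1$ for $|x|\ge1$, and a smooth antiperiodic solution $u_0$ of $Pu_0=0$, with the following properties. On $a\le\rho\le4a$ there is a positive function $\mathcal R(\rho)$ such that
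\begin{equation}\label{u0}
|\partial^\alpha u_0|\le C_\alpha\lambda^{|\alpha|}\mathcal R,\qquad|(\log\mathcal R)'|\le C\lambda,
\end{equation}
\begin{equation}\label{decay}
\mathcal R(\rho)\le Ce^{-2\lambda(\rho'-\rho)/a^2}\,\mathcal R(\rho')\qquad(\rho\le\rho').
\end{equation}
Moreover, there is an interval $I=[\rho_*,\rho_1]\subset[2a,3a]$, of length comparable to $\lambda^{-1}$, on which $|\nabla u_0|\ge\omega\mathcal R/2$ for all $t$.
\end{lemma}

\begin{proof}
We take $u_0=R(r)\cos\omega t$, which is antiperiodic. By Proposition \ref{back}(b), the equation is
$$R''+\kappa R'+\omega^2R=0,\qquad\kappa=(\log\sigma)'+\frac{n-1}r .$$
For $r\le\frac12$ let $\sigma=1$, and let $R$ be a nonzero solution that is regular at the origin. For $r\ge\frac12$ write $R=\mathcal R\cos\theta$ and $R'=-\omega\mathcal R\sin\theta$. The equation becomes
\begin{equation}\label{pruefer}
\theta'=\omega-\kappa\sin\theta\cos\theta,\qquad(\log\mathcal R)'=-\kappa\sin^2\theta .
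\end{equation}
Primes in this proof denote derivatives in $r$.

Choose $\phi\in C_0^\infty(\frac12,1)$ with $0\le\phi\le1$ and $\phi=1$ for $a\le\rho\le4a$. We impose
$$\log\sigma=-\beta\phi(r)\sin2\theta .$$
Then $\kappa=-2\beta\phi\,\theta'\cos2\theta+\kappa_0$, where $\kappa_0=-\beta\phi'\sin2\theta+(n-1)/r$ is bounded. The first equation in (\ref{pruefer}) reads
$$\big(1-\beta\phi\sin2\theta\cos2\theta\big)\theta'=\omega-\kappa_0\sin\theta\cos\theta .$$
This is a regular equation for $\theta$. It defines $\theta$ and $\sigma$, and the second equation then defines $\mathcal R$. For large $\omega$ we have $\omega/2\le\theta'\le2\omega$. Differentiation gives (\ref{sig}) and (\ref{u0}).

Where $\phi=1$,
$$(\log\mathcal R)'=2\beta\,\theta'\cos2\theta\sin^2\theta+O(1).$$
The mean of $\cos2\theta\sin^2\theta$ is $-\frac14$. So $\log\mathcal R+\beta\theta/2$ has bounded oscillation on this interval. Since $\beta\theta'/2\ge\beta\omega/4=2\lambda/a^2$, we obtain (\ref{decay}).

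Finally,
$$|\nabla u_0|^2=\omega^2\mathcal R^2\big(\sin^2\theta\cos^2\omega t+\cos^2\theta\sin^2\omega t\big).$$
We take for $I$ an interval on which $\theta$ runs through $[\pi/6,\pi/3]$ modulo $\pi$.
\end{proof}

\noindent{\em Proof of Theorem \ref{T3}.} Let $N$ be a large integer, to be chosen independently of $\lambda$. Multiply $u_0$ by a constant so that
$$\mathcal R(\rho_*)=\lambda^Ne^{-\lambda/\rho_*}.$$
On $I$, the function $\mathcal R$ is then comparable to $\lambda^Ne^{-\mu}$. Since $|d\mu/d\rho|\le\lambda/a^2$ for $\rho\ge a$, (\ref{decay}) gives
\begin{equation}\label{compare}
\mathcal R\le C\lambda^Ne^{-\mu}\,e^{-\lambda(\rho_*-\rho)/a^2}\qquad(a\le\rho\le\rho_*).
\end{equation}

Let $\chi_0(\rho)$ equal $0$ for $\rho\le a$ and $1$ for $\rho\ge3a/2$. By (\ref{u0}) and (\ref{compare}),
$$\chi_0u_0=O^*(e^{-\mu})\ \hbox{ on }0<\rho<\rho_1,\qquad P(\chi_0u_0)=O^\infty(e^{-\mu}).$$
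The second function is supported in $a\le\rho\le3a/2$. By Proposition \ref{morse} we can choose $U=U_c$ so that $\chi_0u_0+U$ is nondegenerate on $0<\rho\le\rho_*$.

Let $\chi_1(\rho)$ equal $1$ for $\rho\le\rho_*$ and $0$ for $\rho\ge(\rho_*+\rho_1)/2$, with $j$th derivative $O(\lambda^j)$. Define
$$u=\chi_0u_0+\chi_1U .$$
This function is smooth, real and antiperiodic. It vanishes for $|x|\ge1$, and it equals $u_0\not\equiv0$ for $\rho\ge\rho_1$.

The exponents in (\ref{U}) do not depend on $c$ or $N$. So if $N$ is large enough, then for large $\lambda$ we have on $I$
\begin{equation}\label{onI}
|\nabla u|\ge\lambda^Ne^{-\mu},\qquad|\partial^\alpha u|\le C_\alpha\lambda^{N+N_\alpha}e^{-\mu},
\end{equation}
with $N_\alpha$ independent of $N$. In particular $u$ is nondegenerate on all of $0<\rho<\rho_1$.

We have $Pu=E_1+E_2$, where
$$E_1=P(\chi_0u_0)+\chi_1PU,\qquad E_2=[P,\chi_1]U .$$
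The term $E_1$ is $O^\infty(e^{-\mu})$ and vanishes for $\rho\ge\rho_1-\lambda^{-2}$. Proposition \ref{absorb} gives $B_1=O^\infty(1)$, supported in $0\le\rho<\rho_1$, with $\dv(\sigma B_1\nabla u)=-E_1$.

The term $E_2$ is supported where $\rho\in I$. It is $O^*(e^{-\mu})$, with exponents independent of $N$. Put $\sigma B_2=S(J_{E_2},u)$, using (\ref{J}) and (\ref{S}). Then $\dv(\sigma B_2\nabla u)=-E_2$. By (\ref{onI}),
$$\|B_2\|_{C^2}\le C\lambda^{N_0-N},$$
with $N_0$ independent of $N$. We now fix $N>N_0$, large enough for (\ref{onI}).

The matrix $B=B_1+B_2$ is smooth, symmetric and $2T$-periodic, and it is supported in $|x|\le1$. It tends to zero in $C^2$ as $\lambda\to\infty$, and
$$\dv\big(\sigma(G+B)\nabla u\big)=0\qquad\hbox{in }\R^{1+n}.$$
Let $g$ correspond to $\sigma(G+B)$ by (\ref{metric}). It equals $g_0$ for $|x|\ge3/2$. It is uniformly close to $g_0$ when the tolerance in Proposition \ref{back} and the number $\beta$ are small, and $\lambda$ is large. This gives (i).

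The null geodesics of $g$ and their conjugate points are those of $G+B$, since both are conformally invariant. Proposition \ref{back}(c) applies to them for large $\lambda$. A ray that meets $K$ leaves it within time $T_0$, in both time directions, and then continues on a straight line which does not return. Two of its points that lie over $\overline\Omega$ are separated by a time of at most $T_0$. This gives (ii). \hfill$\Box$

\medskip
\noindent{\em Proof of Theorem \ref{T1}.} Take $g_1=g$ and $u$ from Theorem \ref{T3}. For small $\epsilon'>0$, put
$$w=1+\epsilon'u,\qquad g_2=w^{4/(n-1)}g_1 .$$
The function $u$ is bounded, being periodic in $t$ and compactly supported in $x$. Hence $g_2$ satisfies (i). It satisfies (ii) by conformal invariance. Finally, (iii) is Lemma \ref{conf} with $\Gamma=\partial\Omega$. \hfill$\Box$

\end{document}
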